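\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mM}{\mathbb{M}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\vphi}{\varphi}
\newcommand{\muc}{\mu_{\mathrm c}}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\Exp}[1]{\langle #1\rangle}
\newcommand{\veee}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\nvec}{\boldsymbol{n}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sm}{\setminus}

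\title{The $\vphi^4$ two-point function above four dimensions\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $d>4$ and for every strength $\lambda>0$ of the quartic term, the critical two-point function of the nearest-neighbor $\vphi^4$ model equals a constant times $|x|^{2-d}$, up to an error $O(|x|^{\kappa-d})$ for any $\kappa>0$. Near the critical point it agrees with a massive Green function to the same accuracy. The results also hold for the nearest-neighbor Ising model in all $d>4$, and for any finite-range coupling that obeys the infrared bounds. No small parameter is needed. In place of the lace expansion we use a flow that removes random-current clusters, along which the two-point function solves a Riccati equation up to a variance term.
\end{abstract}

\tableofcontents

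\section{Introduction and the main results}
The lattice $\vphi^4$ model is obtained from the Gaussian model by adding a quartic potential of strength $\lambda$ at every site. Above four dimensions this potential is expected to be invisible at long distances, however large $\lambda$ is. In particular, the critical two-point function should be asymptotic to a multiple of $|x|^{2-d}$, as it is when $\lambda=0$.

The methods that apply to every $\lambda$ rest on reflection positivity and correlation inequalities. For the nearest-neighbor model they give an upper bound of order $|x|^{2-d}$ \cite{fss76,s82} and show that scaling limits are Gaussian \cite{a82,f82}; see \cite{adc21} for $d=4$. Duminil-Copin and Panis \cite{dcp25} proved a lower bound of the same order for the $\vphi^4$ and Ising models in $d>4$, and Panis \cite{p26} extended the near-critical Ising bounds to positive fields. These estimates hold up to constants and do not give an asymptotic formula. Recently, Qiu \cite{q26} deduced from reflection positivity that subsequential scaling limits of the two-point function are rotation invariant in $d=3$. That argument gives neither the radial profile nor a rate of convergence.

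Asymptotic formulas, on the other hand, have come from perturbative methods. Sakai \cite{s15} used the Griffiths-Simon construction and the lace expansion to prove the formula for $d>4$ and sufficiently small $\lambda$, with an error $O(|x|^{\kappa-d})$ for some $\kappa<2$. Brydges, Helmuth and Holmes \cite{bhh21} treated weakly coupled models with one or two components, and Liu and Slade \cite{ls24} improved the error term in the regime where the lace expansion converges. For the Ising model, the lace expansion requires the dimension or the range to be large \cite{s07,s22}. The random-walk approach of Duminil-Copin, Markar, Panis and Slade \cite{dmps26} gives near-critical bounds without the lace expansion, but it too needs a small parameter.

In this paper we remove the smallness assumption from the asymptotic formula of \cite{s15}. We also allow any $\kappa>0$ in the error term, and we make the formula uniform near the critical point. As far as we know, even the leading asymptotics was open for general $\lambda$, and for the nearest-neighbor Ising model in, say, $d=5$. We begin with the definitions.

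\subsection{The $\vphi^4$ model}
Let $\sJ:\Zd\to[0,\infty)$ be nonzero, finitely supported and $\Zd$-symmetric (invariant under permutations and sign changes of the coordinates), with $\sJ(o)=0$. It is \emph{nearest-neighbor} if its support is $\{x:|x|=1\}$. For $\lambda>0$, $\mu\in\mR$ and a finite set $\Lambda\subset\Zd$, the Hamiltonian is
\begin{align}
\mathscr{H}_\Lambda(\vphi)=-\frac12\sum_{u,v\in\Lambda}\sJ(v-u)\vphi_u\vphi_v+\sum_{v\in\Lambda}\Big(\frac\mu2\vphi_v^2+\frac\lambda{4!}\vphi_v^4\Big).
\end{align}
The two-point function $G_\mu(x)=\Exp{\vphi_o\vphi_x}_\mu$ is the increasing limit, as $\Lambda\uparrow\Zd$, of the expectation of $\vphi_o\vphi_x$ under the weight $e^{-\mathscr{H}_\Lambda}$. There is a critical point $\muc$ such that $\chi_\mu=\sum_xG_\mu(x)$ is finite exactly when $\mu>\muc$. As $\mu\downarrow\muc$, we have $\chi_\mu\uparrow\infty$ and $G_\mu\uparrow G_{\muc}$. For $\mu>\muc$, let
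\begin{align}
A_\mu=\frac1{\chi_\mu^2}\sum_x|x|^2G_\mu(x).
\end{align}
The Ising model with coupling $\beta\sJ$ has the analogous quantities $G_\beta,\chi_\beta,A_\beta$ and $\betac$, with $\beta<\betac$ in place of $\mu>\muc$.

Write $\veee{x}=|x|\vee1$ and $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ for $k\in[-\pi,\pi]^d$. We say that the \emph{infrared bounds} hold if there is a $K<\infty$ such that, for all $\mu>\muc$ (respectively, all $\beta<\betac$),
\begin{align}\label{eq:IR}
G(x)\le\frac{K}{\veee{x}^{d-2}},\qquad\hat G(k)\le\frac{K}{|k|^2}.
\end{align}
They hold for the nearest-neighbor Ising model, and for the nearest-neighbor $\vphi^4$ model with any $\lambda>0$, whenever $d>2$ \cite{fss76,s82}; see also \cite{adc21}.

For $A>0$ and $m\ge0$, the Green function of $-\frac{A}{2d}\Delta+m$ on $\mR^d$ is
\begin{align}\label{eq:Green}
\cC_{A,m}(x)=\int_0^\infty e^{-ms}p_{As}(x)\dd s,\qquad p_s(x)=\Big(\frac{d}{2\pi s}\Big)^{d/2}e^{-d|x|^2/(2s)}.
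\end{align}

\subsection{The main results}
\begin{thm}\label{thm:main}
Let $d>4$ and let $\lambda>0$ be arbitrary. Suppose that $\sJ$ is nearest-neighbor or, more generally, that \eqref{eq:IR} holds. Then $A=\lim_{\mu\downarrow\muc}A_\mu$ exists in $(0,\infty)$ and, for every $\kappa>0$,
\begin{align}\label{eq:crit}
\Exp{\vphi_o\vphi_x}_{\muc}=\frac{\frac d2\Gamma(\frac{d-2}2)/\pi^{d/2}}{A|x|^{d-2}}+O(|x|^{\kappa-d}).
\end{align}
Moreover, there are $t_0>0$ and $k_0=k_0(\kappa)>0$ such that, uniformly in $\mu\in(\muc,\muc+t_0]$, $x\ne o$ and $|k|\le k_0$,
\begin{align}
\Exp{\vphi_o\vphi_x}_\mu&=\cC_{A_\mu,1/\chi_\mu}(x)+O(|x|^{\kappa-d}),\label{eq:near}\\
\frac1{\hat G_\mu(k)}&=\frac1{\chi_\mu}+\frac{A_\mu}{2d}|k|^2+O\big((\mu-\muc)^{-\kappa}|k|^4\big),\label{eq:fourier}\\
A_\mu&=A+O\big((\mu-\muc)^{1/2-\kappa}\big).\label{eq:rate}
\end{align}
\end{thm}

\begin{thm}\label{thm:Ising}
Let $d>4$. The same conclusions, with $\betac-\beta$ in place of $\mu-\muc$, hold for the nearest-neighbor Ising model, and for every finite-range Ising model that satisfies \eqref{eq:IR}.
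\end{thm}

\begin{rmk}
\begin{enumerate}[(a)]
\item The Green function of simple random walk already has a correction of order $|x|^{-d}$, so we expect the error in \eqref{eq:crit} to be optimal up to $\kappa$. By \eqref{eq:near}, if $\ell\to\infty$ and $\ell^2/\chi_\mu\to m\ge0$, then $\ell^{d-2}G_\mu(\lfloor\ell x\rfloor)\to\cC_{A,m}(x)$ for $x\in\mR^d\sm\{o\}$. Thus the covariance of the Gaussian limits in \cite{a82,f82} is that of a free field.
\item For small $\lambda$, \cite{s15} also gives a linearized Schwinger-Dyson equation, whose kernel is $O(|x|^{-3(d-2)})$, and an expansion of $\muc$. Equation \eqref{eq:fourier} is a Fourier-space counterpart of that equation for all $\lambda$. We do not obtain the pointwise bound on the kernel. For couplings other than nearest-neighbor, \eqref{eq:IR} remains a hypothesis.
\item The proof starts from a standard consequence of the switching lemma. Removing the cluster of a vertex $u$ in a pair of sourceless currents lowers $\Exp{\sigma_a\sigma_b}$, on average, by exactly $\Exp{\sigma_a\sigma_u}\Exp{\sigma_u\sigma_b}$. If clusters are removed at a constant rate, the averaged two-point function therefore solves
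\[
\partial_tg_t=-g_t*g_t-V_t,
\]
where $V_t$ is a covariance. Without $V_t$, the solution would be $1/\hat g_t=1/\hat G+t$. We show that $V_t$ is smaller than $g_t*g_t$ by nearly a factor $t$, whatever $\lambda$ is. Since the removal also makes the system subcritical, $g_t$ has short range, and this forces $1/\hat G$ to be nearly quadratic.

The flow is modeled on the covariance equation in stochastic localization and the Polchinski flow \cite{e13,bbd24}, and its random marks play the role of the ghost field of \cite{abf87}. Unlike stochastic localization, it stays within zero-field ferromagnets. The comparison of moments at two scales in Section~\ref{ss:moments} is in the spirit of \cite{dmps26}.
\end{enumerate}
\end{rmk}

\subsection{Organization}
Section~\ref{s:Ising} reduces the problem to finite Ising models and collects the correlation inequalities we need. Section~\ref{s:proof} constructs the flow and proves both theorems at once.

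From now on $d>4$ and \eqref{eq:IR} holds. We index $G,\chi,A$ by the distance $\tau$ from criticality, defined by
\begin{align}
\mu=\muc+\tau\quad(\vphi^4),\qquad\beta=\betac e^{-2\tau/\nu}\quad(\text{Ising}),
\end{align}
where $\nu$ is the number of sites in the support of $\sJ$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d,\sJ,\lambda,K$ and on auxiliary exponents, but not on $\tau,t,x,k$.

\section{Reduction to finite Ising models}\label{s:Ising}
We first recall the Griffiths-Simon construction (Section~\ref{ss:GS}). We then study the effect of removing random-current clusters (Section~\ref{ss:RC}) and derive some standard bounds on the two-point function (Section~\ref{ss:basic}).

\subsection{The Griffiths-Simon construction}\label{ss:GS}
Let $\mT=(\mathbb{Z}/L\mathbb{Z})^d$ with $L$ large, and let $G_\tau^\mT$ be the two-point function on $\mT$. Put $W=\mT\times\{1,\dots,N\}$ and call $\{x\}\times\{1,\dots,N\}$ the block at $x$. Let
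\begin{align}
\epsilon=\Big(\frac\lambda2N^3\Big)^{-1/4},\qquad\rho=\epsilon^2N=\Big(\frac2{\lambda N}\Big)^{1/2},\qquad I=\frac1N-\mu\epsilon^2.
\end{align}
Consider the Ising model on $W$ in which two distinct vertices have coupling $I$ if they share a block, and coupling $\epsilon^2\sJ(y-x)$ if they lie in the blocks at $x\ne y$. It is ferromagnetic for large $N$. By \cite{sg73}, the variables $\vphi_x=\epsilon\sum_i\sigma_{(x,i)}$ converge as $N\to\infty$, with all their moments, to the $\vphi^4$ model on $\mT$. This remains true if $\mu$ and $\sJ$ depend on $N$ and converge.

When we treat the Ising model itself, we take $N=\epsilon=\rho=1$ and the coupling $\beta\sJ$, and we skip the limit $N\to\infty$.

For a matrix $X$ on $W$, let $[X](x,y)=\epsilon^2\sum_{i,j}X((x,i),(y,j))$. All matrices to which we apply this are invariant under translations and under permutations within blocks. For them we regard $[X]$ as a function of $y-x$, and
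\begin{align}\label{eq:bracket}
\rho\,[XY]=[X]*[Y].
\end{align}
Let $S(a,b)=\Exp{\sigma_a\sigma_b}$, and let $S^2$ be its matrix square. In the $\vphi^4$ case $[S]\to G_\tau^\mT$, so that $S(a,b)=(\epsilon N)^{-2}(G_\tau^\mT(y-x)+o(1))$ for $a\ne b$ in the blocks at $x$ and $y$. Since $N(\epsilon N)^{-4}=\lambda/2$, it follows that for all $a,b$ in these blocks
\begin{align}\label{eq:S2}
S^2(a,b)=\delta_{a,b}+\frac\lambda2(G_\tau^\mT*G_\tau^\mT)(y-x)+o(1).
\end{align}

\subsection{Random currents and cluster removal}\label{ss:RC}
Here $W$ may be any finite set with couplings $J_{a,b}\ge0$. For $U\subset W$, let $S_U(a,b)$ be the two-point function of the model restricted to $U$, with $S_U(a,b)=0$ unless $a,b\in U$. By Griffiths' inequalities, $S_U$ increases with $U$, so $0\le S_U\le S_W=S$.

A current $\nvec$ on $U$ assigns a nonnegative integer $n_e$ to each bond $e\subset U$. Its weight is $w(\nvec)=\prod_eJ_e^{n_e}/n_e!$, and $\partial\nvec$ is the set of vertices $a$ with $\sum_{e\ni a}n_e$ odd. Let $Z_U=\sum_{\partial\nvec=\varnothing}w(\nvec)$, which is the partition function divided by $2^{|U|}$. Let $\mM_U^{ab}$ be the measure giving mass $w(\nvec_1)w(\nvec_2)/Z_U^2$ to each pair of currents with $\partial\nvec_1=\{a\}\triangle\{b\}$ and $\partial\nvec_2=\varnothing$. Its total mass is $S_U(a,b)$. When both currents are sourceless we get a probability measure $\mP_U$, with expectation $\mE_U$. We write $C(u)$ for the cluster of $u$ formed by the bonds on which $\nvec_1+\nvec_2>0$, and $C(\Xi)=\bigcup_{u\in\Xi\cap U}C(u)$.

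The switching lemma \cite{ghs70,a82} says that, for any set $B$ and any function $F$,
\begin{align*}
\sum_{\substack{\partial\nvec_1=B\\ \partial\nvec_2=\{u\}\triangle\{v\}}}w(\nvec_1)w(\nvec_2)F(\nvec_1+\nvec_2)
=\sum_{\substack{\partial\nvec_1=B\triangle\{u\}\triangle\{v\}\\ \partial\nvec_2=\varnothing}}w(\nvec_1)w(\nvec_2)F(\nvec_1+\nvec_2)\ind{v\in C(u)}.
\end{align*}
In particular,
\begin{align}\label{eq:switch}
\mM_U^{ab}\big(u\in C(a)\big)=S_U(a,u)S_U(u,b),\qquad\mP_U\big(a\in C(u)\big)=S_U(a,u)^2.
\end{align}
No current flows between a cluster and its complement, so the weights factorize. This has three consequences. First, under $\mP_U$ and given $C(\Xi)$, the currents on $U\sm C(\Xi)$ have law $\mP_{U\sm C(\Xi)}$; we call this the Markov property. Second, for $C\subset U$,
\begin{align}\label{eq:omega}
\mM_U^{ab}\big(C(a)=C\big)=\omega_{ab}(C)\,\frac{Z_{U\sm C}^2}{Z_U^2},
\end{align}
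where $\omega_{ab}(C)\ge0$ does not depend on $U$. Third, summing over the possible values of $C(\Xi)$ gives
\begin{align}\label{eq:kill}
\mE_U\big[S_{U\sm C(\Xi)}(a,b)\big]=\mM_U^{ab}\big(C(a)\cap\Xi=\varnothing\big).
\end{align}

Parts (i) and (ii) of the next lemma are known (for (ii), compare \cite[Appendix~A]{adc21}). Part (iii) is what will let us bound variances.

\begin{lmm}\label{lmm:removal}
Let $a,b,u\in U$.
\begin{enumerate}[(i)]
\item $\mE_U[S_{U\sm C(u)}(a,b)]=S_U(a,b)-S_U(a,u)S_U(u,b)$.
\item $\mP_U(a,b\in C(u))\le2S_U(u,a)S_U(a,b)S_U(b,u)$.
\item For any $B\subset U$ and any function $\Psi$ from subsets of $W$ to $[0,1]$,
\begin{align}
\Big|\mM_U^{ab}\big[\Psi(C(a))\big]-\mM_{U\sm B}^{ab}\big[\Psi(C(a))\big]\Big|\le\sum_{c\in B}S_U(a,c)S_U(c,b).
\end{align}
\end{enumerate}
\end{lmm}

\begin{proof}
Part (i) is \eqref{eq:kill} with $\Xi=\{u\}$, combined with \eqref{eq:switch}.

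For (ii), condition on $C(b)$ to get $\mP_U(a\in C(u),\,b\notin C(u))=\mE_U[S_{U\sm C(b)}(u,a)^2]$. Hence
\begin{align*}
\mP_U\big(a,b\in C(u)\big)&=\mE_U\big[S_U(u,a)^2-S_{U\sm C(b)}(u,a)^2\big]\\
&\le2S_U(u,a)\,\mE_U\big[S_U(u,a)-S_{U\sm C(b)}(u,a)\big],
\end{align*}
and (i) applies.

For (iii), multiply the couplings of the bonds meeting a set $C\subset U$ by $s\in[0,1]$. Then
\[
\log\frac{Z_U}{Z_{U\sm C}}=\int_0^1\sum_{\{c,c'\}\subset U:\,\{c,c'\}\cap C\ne\varnothing}J_{c,c'}\Exp{\sigma_c\sigma_{c'}}_{U,s}\dd s,
\]
which increases with $U$ by Griffiths' inequalities. By \eqref{eq:omega}, we thus have $\mM_U^{ab}(C(a)=C)\le\mM_{U\sm B}^{ab}(C(a)=C)$ whenever $C\cap B=\varnothing$. Therefore
\[
\mM_U^{ab}[\Psi]-\mM_{U\sm B}^{ab}[\Psi]\le\mM_U^{ab}\big(C(a)\cap B\ne\varnothing\big)\le\sum_{c\in B}S_U(a,c)S_U(c,b).
\]
The same inequality for $1-\Psi$, together with $S_{U\sm B}\le S_U$, bounds the opposite difference.
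\end{proof}

\subsection{Basic bounds on the two-point function}\label{ss:basic}
We write $\Exp{X;Y}=\Exp{XY}-\Exp{X}\Exp{Y}$. We use two classical inequalities, both of which pass to the $\vphi^4$ model in the limit $N\to\infty$. Lebowitz' inequality \cite{l74} is
\[
\Exp{\sigma_a\sigma_b;\sigma_u\sigma_v}\le S(a,u)S(b,v)+S(a,v)S(b,u).
\]
The Simon-Lieb inequality \cite{si80,li80} says that, for $a\in U$,
\begin{align}\label{eq:SL}
S(a,b)\le S_U(a,b)+\sum_{v\in U,\,u\notin U}S_U(a,v)J_{v,u}S(u,b).
\end{align}
We also use the convolution bound \cite[Proposition~1.7]{hhs03}
\begin{align}\label{eq:conv}
\sum_y\veee{y}^{-\alpha}\veee{x-y}^{-\alpha'}\lesssim\veee{x}^{d-\alpha-\alpha'}\qquad[0<\alpha,\alpha'<d,\ \alpha+\alpha'>d].
\end{align}
With \eqref{eq:IR}, it gives $(G_\tau*G_\tau)(x)\lesssim\veee{x}^{4-d}$.

The following is a special case of the inequality of Aizenman and Graham \cite{ag83}. We include the short proof.

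\begin{lmm}\label{lmm:AG}
For $a,b\in W$,
\begin{align}
S^2(a,b)\le\max_cS^2(c,c)\,\Big(S(a,b)+\sum_{u,v}J_{u,v}\Exp{\sigma_a\sigma_b;\sigma_u\sigma_v}\Big).
\end{align}
\end{lmm}

\begin{proof}
If $z\in C\subset W$, then \eqref{eq:SL} gives
\[
S(b,z)\le\ind{b\in C}S(b,z)+\sum_{u,v}\ind{u\in C}S_{W\sm C}(b,v)J_{v,u}S(u,z).
\]
Take $C=C(a)$ and integrate against $\mM_W^{az}$. The left side becomes $S(a,z)S(z,b)$, and the first term on the right becomes $S(a,b)S(b,z)^2$. For the second term, use \eqref{eq:omega} to write a sum over two disjoint clusters, and sum first over the cluster of $a$. By \eqref{eq:switch},
\begin{align*}
\mM_W^{az}\big[\ind{u\in C(a)}S_{W\sm C(a)}(b,v)\big]&=\mM_W^{bv}\big[S_{W\sm C(b)}(a,u)S_{W\sm C(b)}(u,z)\big]\\
&\le S(u,z)\,\mM_W^{bv}\big[S_{W\sm C(b)}(a,u)\big].
\end{align*}
The last factor counts some of the pairs with $\partial\nvec_1=\{a\}\triangle\{b\}\triangle\{u\}\triangle\{v\}$, $\partial\nvec_2=\varnothing$ and $v\notin C(u)$. By the switching lemma, all such pairs together contribute $\Exp{\sigma_a\sigma_b;\sigma_u\sigma_v}$. Now sum over $z$.
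\end{proof}

\begin{prp}\label{prp:basic}
\begin{enumerate}[(i)]
\item For fixed $\tau>0$, the function $G_\tau$ decays exponentially, and so does $G_\tau^\mT$, uniformly in large $L$. Moreover, $G_\tau^\mT(x)\to G_\tau(x)$ as $L\to\infty$.
\item For $0<\tau\le1$, we have $\chi_\tau\asymp1/\tau$ and $0\le G_0(x)-G_\tau(x)\lesssim\tau\veee{x}^{4-d}$.
\end{enumerate}
\end{prp}

\begin{proof}
(i) Since $\chi_\tau<\infty$ and $\sJ$ has finite range, there is a box $U\ni o$ for which the weights $S_U(o,v)J_{v,u}$ in \eqref{eq:SL}, or their $\vphi^4$ analogues, sum to at most $1/2$. Iterating \eqref{eq:SL} gives exponential decay on $\Zd$ and on all large tori. For a box of side $L/2$, these weights then have exponentially small sum. Hence $G_\tau^\mT(x)$ and $G_\tau(x)$ both differ by $o(1)$ from the two-point function of that box.

(ii) Fix $\tau'\in(0,1)$, and let $\chi^\mT=\sum_xG_\tau^\mT(x)$. We claim that, for $L$ large and $\tau\in[\tau',1]$,
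\begin{align}\label{eq:diffineq}
-\partial_\tau\chi^\mT\lesssim(\chi^\mT)^2\lesssim\chi^\mT-\partial_\tau\chi^\mT,
\end{align}
with constants independent of $\tau'$. The first bound is Lebowitz' inequality. For the second, note that $(G_\tau^\mT*G_\tau^\mT)(o)\lesssim1$ by (i), monotonicity and \eqref{eq:IR}. For the Ising model, it then suffices to sum Lemma~\ref{lmm:AG} over $b$. For the $\vphi^4$ model, apply $\rho[\,\cdot\,]$ to Lemma~\ref{lmm:AG} and let $N\to\infty$. Since $\rho\to0$ and $\rho I/\epsilon^2\to1$, only the bonds inside blocks survive on the right. By \eqref{eq:bracket} and \eqref{eq:S2},
\[
(G_\tau^\mT*G_\tau^\mT)(x)\lesssim\sum_z\Exp{\vphi_o\vphi_x;\vphi_z^2}=-2\partial_\tau G_\tau^\mT(x).
\]
This proves \eqref{eq:diffineq}. Thus $y=1/\chi^\mT$ satisfies $y'\lesssim1\lesssim y+y'$. Integrate from $\tau'$ to $\tau$, let $L\to\infty$, and then let $\tau'\downarrow0$. This gives $1/\chi_\tau\asymp\tau$.

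Lebowitz' inequality also gives $-\partial_\tau G_\tau^\mT\lesssim G_\tau^\mT*(\delta+\sJ)*G_\tau^\mT$. Integrating in the same way and using \eqref{eq:conv}, we get the bound on $G_0-G_\tau$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}
We construct the flow in Section~\ref{ss:flow} and bound its spatial moments in Section~\ref{ss:moments}. We then integrate it, first in Fourier space (Section~\ref{ss:fourier}) and then in $x$-space (Section~\ref{ss:x}).

\subsection{The cluster-removal flow}\label{ss:flow}
\begin{prp}\label{prp:flow}
For each $\tau>0$ there are $\Zd$-symmetric functions $g_t$ and $V_t$ on $\Zd$, smooth in $t>0$, such that $g_t$ is continuous at $t=0$ and
\begin{gather}
g_0=G_\tau,\qquad\partial_tg_t=-g_t*g_t-V_t,\label{eq:flow}\\
0\le g_t\le G_{\tau+t},\qquad\hat g_t\ge0,\qquad\hat V_t\ge0,\label{eq:pos}\\
|V_t(x)|\le\sum_z\min\big\{g_t(z)G_\tau(x-z),\;G_\tau(z)g_t(x-z)\big\},\label{eq:Vcrude}\\
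|V_t|\lesssim t\,G_\tau*\Pi_\tau*G_\tau,\qquad\text{where }\ \Pi_\tau(x)=G_\tau(x)\,(G_\tau*G_\tau)(x)^2.\label{eq:Vdiag}
\end{gather}
\end{prp}

\begin{proof}
\emph{Step 1: the flow on $W$.} Take the Ising model of Section~\ref{ss:GS} and sample a pair of currents from $\mP_W$. Give each vertex an independent exponential clock of rate $\rho$. Let $\Xi_t$ be the set of vertices whose clocks have rung by time $t$, and put
\[
U_t=W\sm C(\Xi_t),\qquad S_t=S_{U_t},\qquad s_t=\mE[S_t].
\]
Given $(U_r)_{r\le t}$, no clock in $U_t$ has rung, and the currents on $U_t$ have law $\mP_{U_t}$ by the Markov property. Hence $(U_t)$ is a Markov chain on the subsets of $W$, with generator
\begin{align}
\mathcal{L}f(U)=\rho\sum_{v\in U}\mE_U\big[f(U\sm C(v))-f(U)\big].
\end{align}
Let $P_t$ be its semigroup and let $f_{ab}(U)=S_U(a,b)$. Averaging \eqref{eq:kill} over $\Xi_t$, we get
\begin{align}\label{eq:semigroup}
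P_tf_{ab}(U)=\mM_U^{ab}\big[e^{-\rho t|C(a)|}\big].
\end{align}
By Lemma~\ref{lmm:removal}(i), $\partial_ts_t=-\rho\,\mE[S_t^2]$. That is,
\begin{align}\label{eq:micro}
\partial_ts_t=-\rho(s_t^2+v_t),\qquad v_t(a,b)=\sum_u\Cov\big(S_t(a,u),S_t(u,b)\big).
\end{align}
Both $s_t$ and $v_t$ are positive semidefinite. Since $0\le S_t\le S$,
\begin{align}\label{eq:vcrude}
\big|\Cov\big(S_t(a,u),S_t(u,b)\big)\big|\le\min\big\{s_t(a,u)S(u,b),\;S(a,u)s_t(u,b)\big\}.
\end{align}

\emph{Step 2: the variance bound.} For two functions $f,f'$, differentiating $r\mapsto\mE[(P_{t-r}f)(U_r)(P_{t-r}f')(U_r)]$ gives
\begin{align}\label{eq:carre}
\Cov\big(f(U_t),f'(U_t)\big)=\int_0^t\mE\big[\mathcal{Q}(P_{t-r}f,P_{t-r}f')(U_r)\big]\dd r,
\end{align}
where
\[
\mathcal{Q}(h,h')(U)=\rho\sum_{v\in U}\mE_U\Big[\big(h(U\sm C(v))-h(U)\big)\big(h'(U\sm C(v))-h'(U)\big)\Big].
\]
Take $f=f_{au}$ and $f'=f_{ub}$. By \eqref{eq:semigroup} and Lemma~\ref{lmm:removal}(iii), the two increments are at most
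\[
\sum_{c\in C(v)}S(a,c)S(c,u)\qquad\text{and}\qquad\sum_{c'\in C(v)}S(u,c')S(c',b)
\]
in absolute value. By Lemma~\ref{lmm:removal}(ii), $\sum_v\mP_U(c,c'\in C(v))\le2S(c,c')S^2(c,c')$ for every $U$. The sum over $u$ of $S(c,u)S(u,c')$ gives one more factor $S^2(c,c')$. Hence
\begin{align}\label{eq:vdiag}
|v_t(a,b)|\le2\rho t\,(S\varpi S)(a,b),\qquad\varpi(c,c')=S(c,c')\big(S^2(c,c')\big)^2.
\end{align}

\emph{Step 3: block sums and limits.} Put $g_t=[s_t]$ and $V_t=\rho[v_t]$. By \eqref{eq:bracket}, the relations \eqref{eq:micro} and \eqref{eq:vcrude} become \eqref{eq:flow} and \eqref{eq:Vcrude} on $\mT$, with $[S]$ in place of $G_\tau$. Likewise, \eqref{eq:vdiag} becomes
\[
|V_t|\le2t\,[S]*[\varpi]*[S].
\]
For the Ising model, $[\varpi]=G_\tau^\mT(G_\tau^\mT*G_\tau^\mT)^2$. For the $\vphi^4$ model, $[\varpi]$ converges to $\lambda^2/4$ times this function by \eqref{eq:S2}; the terms with $c=c'$ contribute only $O(\rho)$.

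By \eqref{eq:semigroup}, $g_t(x)$ is holomorphic in $\{\operatorname{Re}t>0\}$, where it is bounded by $[S](x)$. It is also Lipschitz on $[0,\infty)$ with constant $([S]*[S])(x)$. We may therefore use Montel's theorem to let first $N\to\infty$ and then $L\to\infty$ along subsequences, so that $g_t(x)$ and $\partial_tg_t(x)$ converge for all $x$ and $t>0$. By Proposition~\ref{prp:basic}(i) and dominated convergence, $V_t(x)$ converges too, and the identities, the bounds and the positive semidefiniteness are preserved. Only the bound $g_t\le G_{\tau+t}$ remains. It suffices to prove it on $\mT$, after the limit in $N$.

\emph{Step 4: the flow leaves criticality.} Note that $U_t\subset W\sm\Xi_t$.

Consider the $\vphi^4$ model, and let $0<t'<t$. The number of points of $\Xi_t$ in a block is binomial, with mean $(1+o(1))N\rho t\to\infty$. So, with probability tending to $1$, every block of $W\sm\Xi_t$ has at most $N'=\lfloor N(1-\rho t')\rfloor$ vertices. On this event, the block sums of $S_t$ are bounded by those of the model with $N'$ vertices per block and unchanged couplings. Since $N'/N\to1$ and
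\[
I=\frac1{N'}-(\mu+t'+o(1))\epsilon^2,
\]
the latter converge to $G_{\tau+t'}^\mT$. Off this event we use $S_t\le S$. Letting $t'\uparrow t$ gives the bound.

For the Ising model, write the clock at a site as the minimum of $\nu$ independent clocks of rate $1/\nu$, one for each bond at that site. Delete a bond when one of its two clocks rings. The bonds then survive independently with probability $e^{-2t/\nu}$, and each deleted bond meets $\Xi_t$. Hence $S_t$ is at most the two-point function of the bond-diluted model. That function is concave in each coupling, because
\[
\frac{\partial^2}{\partial J_{u,v}^2}\Exp{\sigma_a\sigma_b}=-2\Exp{\sigma_u\sigma_v}\Exp{\sigma_a\sigma_b;\sigma_u\sigma_v}\le0.
\]
By Jensen's inequality, $s_t$ is at most the two-point function at $\beta e^{-2t/\nu}$, which is $G_{\tau+t}^\mT$.
\end{proof}

For fixed $\tau$, both $g_t$ and $V_t$ decay exponentially, uniformly in $t$. This justifies differentiating under the sums below. By \eqref{eq:flow}--\eqref{eq:pos}, $\hat g_t(k)$ is nonincreasing in $t$, and wherever it is positive,
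\begin{align}\label{eq:inverse}
\partial_t\frac1{\hat g_t(k)}=1+e_t(k),\qquad e_t(k)=\frac{\hat V_t(k)}{\hat g_t(k)^2}\ge0.
\end{align}
In particular, $t\hat g_t(0)\le1$.

Fix $C_0\ge2$ such that $1/\chi_\tau\le C_0\tau$ for $\tau\le1$. For such $\tau$, we will twice use the implication
\begin{align}\label{eq:boot}
4C_0^2(\tau+t)^2\hat V_t(0)\le1\ \text{ for all }t\le T\quad\Longrightarrow\quad\frac1{\hat g_t(0)}\le C_0(\tau+t)\ \text{ for all }t\le T.
\end{align}
Indeed, as long as $1/\hat g_t(0)\le2C_0(\tau+t)$, its derivative is at most $2$, and so it is at most $C_0\tau+2t$. The claim follows by continuity.

\subsection{Bounds on the moments}\label{ss:moments}
We next show that $G_\tau$ is essentially supported at distances up to $\tau^{-1/2}$. For the nearest-neighbor model, sharper bounds of this kind are in \cite{dcp25}; we derive what we need from the flow. By \eqref{eq:IR}, \eqref{eq:conv} and $d\ge5$,
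\begin{align}\label{eq:Pi}
\Pi_\tau(x)\lesssim\veee{x}^{-2}G_\tau(x)\lesssim\veee{x}^{-d}.
\end{align}

\begin{lmm}\label{lmm:moments}
For every $p\ge0$ and $\eta>0$, we have $\sum_x\veee{x}^pG_\tau(x)\lesssim\tau^{-1-p/2-\eta}$ for $0<\tau\le1$.
\end{lmm}

\begin{proof}
Let $m_p(f)=\sum_xx_1^pf(x)$ and $M_p(\tau)=m_p(G_\tau)$. By symmetry and H\"older's inequality, it suffices to bound $M_p$ for even $p$. We use induction on $p$; the case $p=0$ is Proposition~\ref{prp:basic}(ii). Let $p\ge2$ and put
\[
u(\tau)=\tau^2M_p(\tau),\qquad\xi=\tau^{-1/2}\vee\big(M_p(\tau)/\chi_\tau\big)^{1/p}.
\]
Then $\xi^p\lesssim\tau^{-p/2}+u(\tau)/\tau$. For even $j\le p$, H\"older's inequality gives $M_j(\tau)\le\chi_\tau\xi^j$. Use the second bound in \eqref{eq:Pi} for $|x|\le\tau^{-1/2}$ and the first one elsewhere. This gives $m_j(\Pi_\tau)\lesssim\xi^j\log(2/\tau)$. Odd moments vanish, so \eqref{eq:Vdiag} and the multinomial theorem yield
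\begin{align}\label{eq:Vmom}
\hat V_t(0)\lesssim\frac{t}{\tau^2}\log\frac2\tau,\qquad|m_p(V_t)|\lesssim\frac{t}{\tau^2}\,\xi^p\log\frac2\tau.
\end{align}

We run the flow up to time $T=\ell\tau$, where $\ell\ge2$ will be fixed below. If $\tau$ is small enough in terms of $\ell$, then \eqref{eq:boot} applies by \eqref{eq:Vmom}. Hence $1/\hat g_t(0)\le2C_0\ell\tau$ for $t\le T$. By \eqref{eq:flow},
\[
\partial_t\frac{m_p(g_t)}{\hat g_t(0)^2}=-\frac1{\hat g_t(0)^2}\bigg(\sum_{\substack{0<j<p\\ j\text{ even}}}\binom pjm_j(g_t)m_{p-j}(g_t)+m_p(V_t)\bigg)+\frac{2m_p(g_t)\hat V_t(0)}{\hat g_t(0)^3}.
\]
The last term is nonnegative. Since $g_t\le G_\tau$, the induction hypothesis bounds the sum over $j$ by $O(\tau^{-2-p/2-\eta})$. Also, $m_p(g_T)\le M_p(\ell\tau)$ by \eqref{eq:pos}. Integrating over $[0,T]$, we obtain
\[
u(\tau)\le C_1u(\ell\tau)+C_\ell\Big(\tau^{1-p/2-\eta}+\tau\log\frac2\tau\,\big(\tau^{1-p/2}+u(\tau)\big)\Big),
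\]
where $C_1$ does not depend on $\ell$. For small $\tau$, the last occurrence of $u(\tau)$ can be absorbed on the left. Then $\tilde u(\tau)=\tau^{p/2-1+\eta}u(\tau)$ satisfies
\[
\tilde u(\tau)\le2C_1\ell^{-\eta}\,\tilde u(\ell\tau)+C_\ell'\qquad[\tau\le\tau_\ell],
\]
for some $\tau_\ell\in(0,1/\ell]$. Choose $\ell$ with $2C_1\ell^{-\eta}\le1/2$. Since $\tilde u$ is bounded on $[\tau_\ell,1]$, iteration shows that it is bounded on $(0,1]$. This is the claim.
\end{proof}

From now on we write $\theta=\theta_t=\tau+t$.

\begin{prp}\label{prp:bounds}
For $p\ge0$, $0<\eta<1$ and $\theta\le1$,
\begin{align}
|V_t(x)|&\lesssim t\,\veee{x}^{4-d+\eta},\label{eq:Vpt}\\
\sum_x\veee{x}^p\big(g_t(x)+|V_t(x)|\big)&\lesssim\theta^{-1-p/2-\eta}.\label{eq:mom}
\end{align}
Moreover, there is a $t_0\in(0,1/2]$ such that, for $\tau,t\le t_0$,
\begin{align}\label{eq:size}
\hat g_t(0)\asymp\frac1\theta,\qquad0\le\hat g_t(k)\lesssim\frac1{\theta+|k|^2}.
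\end{align}
\end{prp}

\begin{proof}
The bound \eqref{eq:Vpt} follows from \eqref{eq:Vdiag}, \eqref{eq:conv} and $\Pi_\tau(x)\lesssim\veee{x}^{-d+\eta}$. The part of \eqref{eq:mom} that concerns $g_t$ follows from $g_t\le G_\theta$ and Lemma~\ref{lmm:moments}.

For $V_t$, let $R=\theta^{-1/2-\eta'}$ with $\eta'>0$ small. By \eqref{eq:Vpt}, the sum over $|x|\le R$ is $O(\theta R^{p+4+\eta'})$, which is small enough. For $|x|>R$, \eqref{eq:Vcrude} and Lemma~\ref{lmm:moments} give, for any $q>0$,
\[
|V_t(x)|\le2K\sum_{|z|\ge|x|/2}g_t(z)\lesssim\theta^{-2-q/2}|x|^{-q}.
\]
So the sum over $|x|>R$ is $O(\theta^{-2-q/2}R^{d+p-q})$, which is $O(1)$ for large $q$.

By \eqref{eq:mom}, $\theta^2\hat V_t(0)\lesssim\theta^{1/2}$. Thus \eqref{eq:boot} gives $\hat g_t(0)\gtrsim1/\theta$ if $t_0$ is small. Finally, $\hat g_t(k)\le\hat g_t(0)\le\chi_\theta\lesssim1/\theta$ and $\hat g_t(k)\le\hat G_\tau(k)\le K|k|^{-2}$.
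\end{proof}

\subsection{The inverse of the two-point function}\label{ss:fourier}
We now assume $\tau,t\le t_0$, and we put
\begin{align}
Q_t(k)=t+\frac1{\chi_\tau}+\frac{A_\tau}{2d}|k|^2.
\end{align}

\begin{prp}\label{prp:fourier}
We have $A_\tau\asymp1$. For each $\eta\in(0,1/10)$ there is a $k_0>0$ such that, for $|k|\le k_0$,
\begin{align}\label{eq:expansion}
\bigg|\frac1{\hat g_t(k)}-Q_t(k)\bigg|\lesssim\theta^{-7\eta}(\theta+|k|^2)^2.
\end{align}
At $t=0$, the right side can be replaced by $\tau^{-7\eta}|k|^4$.
\end{prp}

\begin{proof}
By \eqref{eq:mom}, the $k$-derivatives of order $j$ of $\hat g_s$ and $\hat V_s$ are $O(\theta_s^{-1-j/2-\eta})$. Together with \eqref{eq:size} and symmetry, this gives a $c\in(0,1]$ such that
\begin{align}\label{eq:region}
\hat g_s(k)\gtrsim\frac1{\theta_s}\qquad\text{whenever }|k|^2\le c\,\theta_s^{1+\eta}.
\end{align}
Let $k_0^2=c\,t_0^{1+\eta}$. For $|k|\le k_0$ we have $\hat g_s(k)\ge\hat g_{t_0}(k)>0$, so \eqref{eq:inverse} holds for all $s\le t_0$.

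In the region \eqref{eq:region}, the derivatives of $e_s=\hat V_s/\hat g_s^2$ of order $j\le4$ are $O(\theta_s^{1-j/2-5\eta})$. By $\Zd$-symmetry, the Taylor expansion of $e_s$ therefore has the form
\begin{align}\label{eq:taylor}
e_s(k)=e_s(0)+b_s|k|^2+r_s(k),\qquad e_s(0)\lesssim\theta_s^{1-5\eta},\qquad|b_s|\lesssim\theta_s^{-5\eta}.
\end{align}
We claim that
\begin{align}\label{eq:rem}
|r_s(k)|\lesssim\theta_s^{-1-7\eta}|k|^4\qquad\text{for all }|k|\le k_0.
\end{align}
In the region \eqref{eq:region}, this follows from Taylor's theorem. Outside it, there is a $T\in(s,t_0]$ with $|k|^2=c\,\theta_T^{1+\eta}$. By monotonicity, $\hat g_s(k)\ge\hat g_T(k)\gtrsim1/\theta_T$. So each of $e_s(k)$, $e_s(0)$ and $b_s|k|^2$ is $O(\theta_s^{-1-5\eta}\theta_T^2)$. Since $\theta_T^2\lesssim\theta_s^{-2\eta}|k|^4$, this proves \eqref{eq:rem}.

At time $t_0$, Taylor's theorem gives $1/\hat g_{t_0}(k)=1/\hat g_{t_0}(0)+a|k|^2+O(|k|^4)$ for $|k|\le k_0$, with $a=O(1)$. Integrating \eqref{eq:inverse} from $t$ to $t_0$, we find
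\begin{align}\label{eq:integrated}
\frac1{\hat g_t(k)}=\frac1{\hat g_t(0)}+a_t|k|^2+O(\theta^{-7\eta}|k|^4),\qquad a_t=a-\int_t^{t_0}b_s\dd s.
\end{align}
Comparison with the Taylor expansion of $1/\hat G_\tau$ shows that $a_0=A_\tau/(2d)$. This proves the statement for $t=0$. It also shows that $A_\tau\lesssim1$, because the bound on $b_s$ is integrable. For $t>0$, \eqref{eq:inverse} and \eqref{eq:taylor} give
\[
\frac1{\hat g_t(0)}=\frac1{\chi_\tau}+t+O(\theta^{2-5\eta}),\qquad a_t=a_0+O(\theta^{1-5\eta}),
\]
and \eqref{eq:expansion} follows.

Finally, \eqref{eq:IR} implies $\chi_\tau\le CR^2+R^{-2}A_\tau\chi_\tau^2$ for all $R\ge1$. Decreasing $t_0$ if necessary, we may take $R^2=\chi_\tau/(2C)$, and we get $A_\tau\gtrsim1$.
\end{proof}

This proves \eqref{eq:fourier}. It also shows that $Q_t(k)\asymp\theta+|k|^2$.

\subsection{The asymptotic formula}\label{ss:x}
To obtain pointwise estimates, we express $G_\tau$ through high convolution powers of $g_t$, whose Fourier transforms decay quickly. Fix an integer $n>d/2$ and let $H_t=\sum_{j=0}^{n-1}t^jg_t^{*(j+1)}$. Then $H_0=G_\tau$. When we differentiate $H_t$ using \eqref{eq:flow}, the terms without $V_t$ telescope, and we obtain
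\begin{align}\label{eq:Gdecomp}
G_\tau=H_{t_0}+\int_0^{t_0}nt^{n-1}g_t^{*(n+1)}\dd t+\sum_{j=0}^{n-1}(j+1)\int_0^{t_0}t^jg_t^{*j}*V_t\dd t.
\end{align}
The continuum counterpart of this identity is
\begin{align}\label{eq:Cdecomp}
\cC_{A_\tau,1/\chi_\tau}=\int_0^\infty nt^{n-1}h_t\dd t,\qquad h_t(x)=\int_0^\infty\frac{s^n}{n!}e^{-(t+1/\chi_\tau)s}p_{A_\tau s}(x)\dd s.
\end{align}
The Fourier transform of $h_t$ on $\mR^d$ is $Q_t^{-n-1}$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:Ising}]
We first prove \eqref{eq:near}. Fix $\eta\in(0,1/10)$, and let $r=|x|$ and $\theta_*=r^{-2+\eta}$. Both $G_\tau(x)$ and $\cC_{A_\tau,1/\chi_\tau}(x)$ are bounded for $x\ne o$, so we may assume that $r$ is large enough that $\theta_*<t_0$. We split the integrals in \eqref{eq:Gdecomp} and \eqref{eq:Cdecomp} according to whether $\theta=\tau+t$ exceeds $\theta_*$.

\emph{The range $\theta>\theta_*$.} Let $f$ be a convolution of at most $n+1$ factors, each equal to $g_t$ or $V_t$. By \eqref{eq:mom}, $\sum_y\veee{y}^p|f(y)|\lesssim\theta^{-2(n+1)-p/2}$. Hence
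\[
|f(x)|\lesssim\theta^{-2(n+1)}(\theta r^2)^{-p/2}\le r^{4(n+1)-\eta p/2},
\]
which is $O(r^{-d})$ for large $p$. This disposes of $H_{t_0}(x)$ and of this range in \eqref{eq:Gdecomp}. In \eqref{eq:Cdecomp} we have $h_t(x)\lesssim\theta^{d/2-n-1}e^{-c\sqrt\theta\,r}$, so this range contributes
\[
O\Big(\int_{\theta_*}^\infty\theta^{d/2-2}e^{-c\sqrt\theta\,r}\dd\theta\Big)=O(r^{-d}).
\]

\emph{The terms containing $V_t$, for $\theta\le\theta_*$.} For $j\ge1$, the function $t^jg_t^{*j}$ has total mass at most $1$. Its value at $y$ is $O(t\veee{y}^{2-d})$, because one of the $j$ steps has length at least $|y|/j$. Use \eqref{eq:Vpt}, and split the convolution according to whether $|x-y|\ge r/2$. We get
\[
\big|(t^jg_t^{*j}*V_t)(x)\big|\lesssim t\,r^{4-d+\eta}+t\,r^{2-d}\cdot t\,r^{4+\eta}\lesssim t\,r^{4-d+2\eta}.
\]
For $j=0$ the same bound is immediate. Its integral over $t\le\theta_*$ is $O(r^{-d+4\eta})$.

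\emph{The main term, for $\theta\le\theta_*$.} Extend $\hat g_t$ by zero outside $[-\pi,\pi]^d$. Then, for all $k\in\mR^d$,
\[
\big|\hat g_t(k)^{n+1}-Q_t(k)^{-n-1}\big|\lesssim\theta^{-7\eta}(\theta+|k|^2)^{-n}.
\]
For $|k|\le k_0$, this follows from \eqref{eq:size}, \eqref{eq:expansion} and the mean value theorem. For $|k|>k_0$, each of the two terms obeys the bound separately. By Fourier inversion and $n>d/2$,
\[
\big|g_t^{*(n+1)}(x)-h_t(x)\big|\lesssim\theta^{d/2-n-7\eta}.
\]
Multiplying by $nt^{n-1}\le n\theta^{n-1}$ and integrating over $\theta\le\theta_*$ gives
\[
O\big(\theta_*^{d/2-7\eta}\big)=O\big(r^{-d+(d/2+14)\eta}\big).
\]
Since $\eta$ is arbitrarily small, \eqref{eq:near} follows.

Next, since $A_\tau\asymp1$, there is a sequence $\tau_j\downarrow0$ along which $A_{\tau_j}\to A\in(0,\infty)$. Passing to the limit in \eqref{eq:near} gives $G_0(x)=\cC_{A,0}(x)+O(|x|^{\kappa-d})$. Evaluating the integral in \eqref{eq:Green} turns this into \eqref{eq:crit}.

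It remains to prove \eqref{eq:rate}, which also shows that $A_\tau\to A$ without passing to a subsequence. By \eqref{eq:Green} and $1-e^{-ms}\le ms$,
\[
0\le\cC_{A_\tau,0}(x)-\cC_{A_\tau,1/\chi_\tau}(x)\lesssim\tau|x|^{4-d}.
\]
Combining this with \eqref{eq:crit}, \eqref{eq:near} and Proposition~\ref{prp:basic}(ii), we obtain
\[
\bigg|\frac1{A_\tau}-\frac1A\bigg|\lesssim\tau|x|^2+|x|^{\kappa-2}\qquad[x\ne o].
\]
The choice $|x|\asymp\tau^{-1/4}$ gives \eqref{eq:rate}. In the Ising case $\tau\asymp\betac-\beta$, so both theorems are proved.
\end{proof}

\end{document}
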